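\documentclass[11pt,a4paper]{amsart}
\usepackage[left=3cm,right=3cm,top=2.5cm,bottom=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rke}[thm]{Remark}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\pd}{\operatorname{pd}}
\newcommand{\grade}{\operatorname{grade}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Spec}{\operatorname{Spec}}
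\newcommand{\ch}{\operatorname{ch}}
\newcommand{\at}{\operatorname{at}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pw}[1]{^{\langle #1\rangle}}

\title[Higher conormal modules and differential forms]{Higher conormal modules and
differential forms of finite projective dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve two higher order forms of Vasconcelos' problem of recognizing complete
intersections by projective dimension. First, an ideal $I$ of finite projective dimension
in a local ring is generated by a regular sequence as soon as a single module
$I^n/I^{n+1}$, $n\geqslant1$, has finite projective dimension over the quotient ring. For
$n=1$ this is a theorem of Briggs. Second, on a $d$-dimensional variety in characteristic
zero the sheaf of K\"ahler $p$-forms, $1\leqslant p\leqslant d+1$, has finite projective
dimension exactly when the variety is a local complete intersection that is smooth in
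codimension $p-1$. The proofs combine a tensor nilpotence argument, applied inside a
complete intersection containing the given scheme, with a local Riemann--Roch computation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All rings in this paper are commutative and Noetherian. We fix a local ring $(Q,\m,k)$ and
a proper ideal $I$, and we write $R:=Q/I$ and $C:=I/I^2$. We call $I$ a \emph{complete
intersection} if it is generated by a regular sequence, possibly empty. A regular sequence
of maximal length in $I$ cuts out a complete intersection $Z$ containing $\Spec(R)$. We
will prove that $Z=\Spec(R)$ by choosing the equations of $Z$ among elements of the
following kind.

\begin{defn}\label{def:detected}
An element $f\in I$ is \emph{detected} if there exist an integer $n\geqslant1$, a finitely
generated $R$-module $N$ with $\pd_RN<\infty$ and an $R$-linear map
$\varphi:C^{\otimes n}\to N$ such that
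\[\varphi(f\otimes\cdots\otimes f)\notin\m N.\]
\end{defn}

This property depends only on the class of $f$ in $I/\m I$. When $I$ is a complete
intersection, the \emph{higher conormal modules} $I^n/I^{n+1}$ are free over $R$. Our
first result is a converse that needs only one of them. A bar denotes integral closure.

\begin{thmx}\label{thm:A}
Suppose $\pd_QR<\infty$. If for some $n\geqslant1$ one of the $R$-modules
\[I^n/I^{n+1},\qquad \overline{I^n}\big/\overline{I^{n+1}}\]
has finite projective dimension, then $I$ is a complete intersection.
\end{thmx}

When $I/I^2$ is free, the conclusion is due to Ferrand \cite{Fe} and Vasconcelos
\cite{V67}. Vasconcelos \cite{V78} conjectured that $\pd_R I/I^2<\infty$ suffices. This was
proved by Avramov and Herzog \cite{AH} for graded algebras in characteristic zero and by
Briggs \cite{Br} in general. Earlier criteria involving higher powers, such as those of
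Cowsik and Nori \cite{CN} and of H\`a and Minh \cite{HM}, rest on Cohen--Macaulay
hypotheses; the former concerns all the powers at once and the latter squarefree monomial
ideals. Theorem~\ref{thm:A} has no hypothesis on depth or on the characteristic.

Now let $X$ be a scheme of finite type over a field $\Bbbk$. Write
$\Omega^p_X:=\bigwedge^p\Omega^1_{X/\Bbbk}$, and let $\dim_xX$ be the largest dimension of
an irreducible component of $X$ passing through a point $x$. Recall that a ring satisfies
$(R_i)$ if its localizations of dimension at most $i$ are regular.

\begin{thmx}\label{thm:B}
Suppose $\operatorname{char}(\Bbbk)=0$. Let $x\in X$ and $1\leqslant p\leqslant\dim_xX+1$.
The following are equivalent:
\begin{enumerate}
\item[\rm(i)] $\Omega^p_{X,x}$ has finite projective dimension over $\Or_{X,x}$;
\item[\rm(ii)] $\Or_{X,x}$ is a complete intersection ring that satisfies $(R_{p-1})$.
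\end{enumerate}
\end{thmx}

That (ii) implies (i) is classical (see \cite{Le}). For $p=1$ the converse is Vasconcelos'
conjecture on the module of differentials \cite{V78}; it was obtained in \cite{AH} for
graded algebras and in \cite{Br} under an extra hypothesis, and its history is told in
\cite{HBI}. Our main interest is in the range $p\geqslant2$, where finite projective
dimension also forces the singular locus to be small. We have not seen Theorem~\ref{thm:A}
for $n\geqslant2$, or Theorem~\ref{thm:B} for $p\geqslant2$, either proved or formally
conjectured in print. If $X$ is generically smooth, the complete intersection property
follows from (i) in every characteristic (Proposition~\ref{prop:forms}), while
$(R_{p-1})$ does not (Example~\ref{ex:char}).

Both theorems rely on a descent statement. If $f\in I$ is a detected nonzerodivisor, then
\begin{equation}\label{eq:descent}
\pd_QR<\infty\quad\Longrightarrow\quad\pd_{Q/(f)}R<\infty .
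\end{equation}
The idea of testing $C$ by maps to modules of finite projective dimension is due to Briggs
\cite{Br}, who uses such maps to produce radical elements in the homotopy Lie algebra.
Radical elements were related to support varieties by Briggs, Grifo and Pollitz \cite{BGP},
and these two papers are the closest antecedents of \eqref{eq:descent} for $n=1$. Our proof
avoids the homotopy Lie algebra. It uses the Atiyah class, which also plays a central role
in \cite{BI}, and the d\'evissage behind the tensor nilpotence theorems of Hopkins, Neeman
and Thomason \cite{Ho,Ne,Th}. In this form the argument is the same for every $n$.

Taking $n$ large in Theorem~\ref{thm:A} gives a statement about blowups.

\begin{corx}\label{cor:C}
Let $Y$ be a closed subscheme of a Noetherian scheme $V$ such that $\Or_Y$ has finite
Tor-dimension over $\Or_V$, and let $D$ be the exceptional divisor of the blowup of $V$
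along $Y$. Then $Y\hookrightarrow V$ is a regular immersion if and only if $D\to Y$ has
finite Tor-dimension.
\end{corx}

Here is the plan of the paper. In Section~\ref{sec:operator} we compare the cohomology
operator of $Q/(f)$ with the Atiyah class and prove \eqref{eq:descent}. In
Section~\ref{sec:criterion} we construct $Z$, derive a general complete intersection
criterion, and deduce Theorem~\ref{thm:A} and Corollary~\ref{cor:C}. In
Section~\ref{sec:Euler} we use the canonical map from top forms to the dualizing sheaf to
show that certain Euler characteristics vanish. In Section~\ref{sec:forms} we prove
Theorem~\ref{thm:B} and apply it to Hochschild homology.

\section{The cohomology operator of a hypersurface}\label{sec:operator}

In this section $f\in I$ is a nonzerodivisor of $Q$ and $S:=Q/(f)$. Complexes are graded
homologically and $[1]$ raises degrees by one. We write $D_+(R)$ for the derived category
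of complexes whose homology modules are finitely generated and vanish in degrees $\ll0$,
and similarly for $S$. A complex is \emph{perfect} if it is quasi-isomorphic to a bounded
complex of finite free modules. Tensor products of objects of $D_+(R)$ are derived and
taken over $R$. The $m$-th derived tensor power of an object or of a morphism is indicated
by the exponent $\langle m\rangle$. We identify an element of an $R$-module $N$ with the
corresponding morphism $R\to N$; in particular we have a morphism $f:R\to C$.

\subsection{The operator and the Atiyah class}

We recall Eisenbud's construction \cite[Section 1]{Ei80}. Let $(G,\partial)$ be a bounded
below complex of finite free $S$-modules. Lift it to a graded free $Q$-module $\tilde G$
with an endomorphism $\tilde\partial$ of degree $-1$, and write
$\tilde\partial^2=f\tilde t$. The reduction of $\tilde t$ is a chain map $G\to G[2]$. These
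maps define a natural transformation $t_M:M\to M[2]$ on $D_+(S)$ that commutes with shifts.
Thus $\Ext^*_S(M,k)$ is a graded $k[t]$-module, functorially in $M$. There is an exact
sequence
\begin{equation}\label{eq:LES}
\Ext^{i+1}_Q(M,k)\longrightarrow\Ext^i_S(M,k)\xrightarrow{\ t\ }\Ext^{i+2}_S(M,k)
\longrightarrow\Ext^{i+2}_Q(M,k),
\end{equation}
because $\tilde G\oplus\tilde G[1]$, with differential
$(a,b)\mapsto(\tilde\partial a+fb,\,-\tilde ta-\tilde\partial b)$, is a free resolution of
$G$ over $Q$. Set
\[E(M):=\Ext^*_S(M,k)[t^{-1}].\]
The contravariant functor $E$ takes a distinguished triangle $M'\to M\to M''$ to an exact
sequence $E(M'')\to E(M)\to E(M')$. We apply it to $R$-complexes by restriction of scalars.

\begin{lm}\label{lm:Atiyah}
For each $P\in D_+(R)$ there is a morphism $a_P:P\to P\otimes C[2]$ in $D_+(R)$ whose image
in $D_+(S)$ is $(1_P\otimes f)[2]\circ t_P$.
\end{lm}

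\begin{proof}
We may assume that $P$ is a bounded below complex of finite free $R$-modules. Lift it to a
graded free $Q$-module $\tilde P$ with an endomorphism $\tilde d$. The image of $\tilde d^2$
lies in $I\tilde P$, and $\tilde d^2$ commutes with $\tilde d$. Hence $\tilde d^2$ induces
a chain map of $R$-complexes
\[a_P:P=\tilde P/I\tilde P\longrightarrow (I\tilde P/I^2\tilde P)[2]=P\otimes C[2].\]
Let $\rho:G\to P$ be a free resolution over $S$. Choose $\tilde G,\tilde\partial,\tilde t$
as above and a lift $\tilde\rho:\tilde G\to\tilde P$ of $\rho$. The map
$\tilde s:=\tilde d\tilde\rho-\tilde\rho\tilde\partial$ takes values in $I\tilde P$, and so
it sends $f\tilde G$ into $I^2\tilde P$. We have
\[\tilde d\tilde s+\tilde s\tilde\partial=\tilde d^2\tilde\rho-f\tilde\rho\tilde t.\]
Modulo $I^2\tilde P$ this says that $\tilde s$ induces a homotopy between $a_P\circ\rho$ and
$(1_P\otimes f)[2]\circ\rho[2]\circ t_G$.
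\end{proof}

\begin{lm}\label{lm:vanishing}
If $P$ is a perfect $R$-complex, then $E(1_P\otimes f\pw{m})=0$ for all $m\gg0$.
\end{lm}

\begin{proof}
Compose the morphisms of Lemma~\ref{lm:Atiyah} for the complexes $P\otimes C\pw{i}$,
$0\leqslant i<m$. We get a morphism
\[\alpha_m:P\longrightarrow P\otimes C\pw{m}[2m]\]
in $D_+(R)$. By naturality of $t$, its image in $D_+(S)$ is
$(1_P\otimes f\pw{m})[2m]\circ t_P^m$. Represent $P$ by a complex of free modules
concentrated in degrees $u,\ldots,w$. The target of $\alpha_m$ is represented by a complex
concentrated in degrees $\geqslant u+2m$, so $\alpha_m=0$ once $2m>w-u$. The lemma follows
because $t$ is invertible on $E(P)$.
\end{proof}

\subsection{Descent of finite projective dimension}

The next lemma is the elementary step in the proof of tensor nilpotence (cf.\
\cite[Section 3]{Th}). It matters here that the morphisms may be different and that the
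number of factors does not depend on them.

\begin{lm}\label{lm:nilpotence}
Let $M\in D_+(R)$ have total homology of finite length $\ell$. For $i=1,\ldots,\ell$ let
$b_i:F_i\to R$ be a morphism in $D_+(R)$ with $1_k\otimes b_i=0$. Then
$1_M\otimes b_1\otimes\cdots\otimes b_\ell=0$.
\end{lm}

\begin{proof}
We use induction on $\ell$, the case $\ell=0$ being trivial. A copy of $k$ inside the top
homology of $M$ gives a distinguished triangle
$k[s]\xrightarrow{\iota}M\to M''$, where the homology of $M''$ has length $\ell-1$. Set
$F:=F_1\otimes\cdots\otimes F_{\ell-1}$ and $b:=b_1\otimes\cdots\otimes b_{\ell-1}$. By
induction $1_{M''}\otimes b=0$. Hence $1_M\otimes b=\iota\circ\beta$ for some
$\beta:M\otimes F\to k[s]$. Therefore
\[1_M\otimes b\otimes b_\ell=\iota\circ(\beta\otimes b_\ell)
=\iota\circ(1_{k[s]}\otimes b_\ell)\circ(\beta\otimes1_{F_\ell})=0.\qedhere\]
\end{proof}

\begin{prop}\label{prop:descent}
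If $\pd_QR<\infty$ and $f$ is detected, then $\pd_SR<\infty$.
\end{prop}

\begin{proof}
Take $n$, $N$ and $\varphi$ as in Definition~\ref{def:detected} and set
$v:=\varphi(f\otimes\cdots\otimes f)$. We first prove the following.
\begin{itemize}
\item[$(*)$] For every perfect $R$-complex $P$ there exist a perfect $R$-complex $F$ and a
morphism $b:F\to R$ such that $1_k\otimes b=0$ and $E(1_P\otimes b):E(P)\to E(P\otimes F)$
is injective.
\end{itemize}
The morphism $v:R\to N$ is the composite of $f\pw{n}$, the truncation
$C\pw{n}\to H_0(C\pw{n})=C^{\otimes n}$, and $\varphi$. So $v\pw{j}$ factors through
$f\pw{nj}$. By Lemma~\ref{lm:vanishing} we can choose $j\geqslant1$ with
$E(1_P\otimes v\pw{j})=0$. Complete $v\pw{j}$ to a distinguished triangle
\[F\xrightarrow{\ b\ }R\xrightarrow{\ v\pw{j}\ }N\pw{j}.\]
Since $\pd_RN<\infty$, the complex $F$ is perfect. Tensoring the triangle with $P$ and
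applying $E$, we see that $E(1_P\otimes b)$ is injective. Since $v\notin\m N$, the morphism
$1_k\otimes v\pw{j}$ is nonzero on $H_0$. It is thus a split monomorphism in the derived
category of $k$, which forces $1_k\otimes b=0$. This proves $(*)$.

Let $\mathbf{y}$ be a sequence of generators of $\m$ and let $P_0$ be the Koszul complex of
$\mathbf y$ on $R$. Its total homology has finite length $\ell$. For $i=1,\ldots,\ell$ apply
$(*)$ to $P_{i-1}$ to get $b_i:F_i\to R$, and set $P_i:=P_{i-1}\otimes F_i$. The composite
\[E(P_0)\longrightarrow E(P_1)\longrightarrow\cdots\longrightarrow E(P_\ell)\]
is injective. It is induced by $1_{P_0}\otimes b_1\otimes\cdots\otimes b_\ell$, which is zero
by Lemma~\ref{lm:nilpotence}. Hence $E(P_0)=0$.

Because $\pd_QR<\infty$, the complex $P_0$ is perfect over $Q$. By \eqref{eq:LES} the map
$t:\Ext^i_S(P_0,k)\to\Ext^{i+2}_S(P_0,k)$ is bijective for $i\gg0$. So $E(P_0)=0$ means that
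$\Ext^i_S(P_0,k)=0$ for $i\gg0$. Finally, let $G$ be the minimal free resolution of $R$ over
$S$. The tensor product of $G$ with the Koszul complex of $\mathbf y$ on $S$ is a minimal
free resolution of $P_0$ over $S$. It is therefore bounded, and so is $G$.
\end{proof}

Proposition~\ref{prop:descent} handles one equation at a time. Next we apply it to all the
hypersurfaces in the linear system that defines $Z$.

\section{A complete intersection criterion}\label{sec:criterion}

\subsection{The enveloping complete intersection}

We need the following consequence of the description of support varieties by hypersurfaces
(see \cite[Section 3]{Av} and \cite[Theorem 2.5]{AB}).

\begin{thm}[Avramov]\label{thm:Avramov}
Suppose $k$ is algebraically closed. Let $f_1,\ldots,f_g\in\m$ be a regular sequence and let
$M$ be a finitely generated $Q/(f_1,\ldots,f_g)$-module with $\pd_QM<\infty$. Assume that
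$M$ has finite projective dimension over $Q/(\sum a_if_i)$ whenever $a_1,\ldots,a_g\in Q$
are not all in $\m$. Then $M$ has finite projective dimension over $Q/(f_1,\ldots,f_g)$.
\end{thm}

\begin{thm}\label{thm:criterion}
Suppose $k$ is algebraically closed and $\pd_QR<\infty$. Set $g:=\grade I$. If $I/\m I$ has
a subspace of dimension $g$ all of whose nonzero vectors are detected, then $I$ is a
complete intersection.
\end{thm}

\begin{proof}
Lift a basis of the subspace to $h_1,\ldots,h_g\in I$. Since $\grade I^2=g$, the coset form
of prime avoidance \cite[Theorem 124]{Ka} lets us choose successively $f_i\in h_i+I^2$ so
that $f_1,\ldots,f_g$ is a regular sequence. Set $\Or_Z:=Q/(f_1,\ldots,f_g)$. If the $a_i$
are not all in $\m$, then $\sum a_if_i$ is a detected nonzerodivisor. By
Proposition~\ref{prop:descent} and Theorem~\ref{thm:Avramov}, $R$ has a finite free
resolution over $\Or_Z$.

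We conclude with a classical argument of Auslander and Buchsbaum, which shows that the
scheme residual to $\Spec(R)$ in $Z$ is empty. Let $r$ be the alternating sum of the ranks
in the resolution. For every associated prime $\q$ of $\Or_Z$ the ring $\Or_{Z,\q}$ has
depth zero, so $R_\q$ is a free $\Or_{Z,\q}$-module of rank $r$. The ideal $I\Or_Z$ has
grade zero, so it lies in one of these primes, and hence $r=1$. Therefore $I\Or_{Z,\q}=0$
for every associated prime $\q$. This gives $I\Or_Z=0$, that is, $I=(f_1,\ldots,f_g)$.
\end{proof}

\begin{rke}\label{rke:extension}
There is always a flat local homomorphism $Q\to Q'$ such that $\m Q'$ is the maximal ideal
of $Q'$ and $Q'/\m Q'$ is algebraically closed \cite[$0_{\mathrm{III}}$, 10.3.1]{EGA}. Base
change to $Q'$ preserves finiteness of projective dimension over $Q$ and over $R$. It also
preserves the grade and the minimal number of generators of $I$. So $I$ is a complete
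intersection if $IQ'$ is.
\end{rke}

In \cite[Theorem 3.1]{Br} the conclusion of the next corollary is reached under the
assumption that $\varphi\otimes k$ is injective.

\begin{cor}\label{cor:rank}
Suppose $\pd_QR<\infty$. Let $\varphi:C\to N$ be a map to a finitely generated $R$-module of
finite projective dimension. If $\varphi\otimes_Rk$ has rank at least $\grade I$, then $I$
is a complete intersection.
\end{cor}

\begin{proof}
By Remark~\ref{rke:extension} we may assume that $k$ is algebraically closed. Apply
Theorem~\ref{thm:criterion} to a subspace that meets the kernel of $\varphi\otimes_Rk$
trivially.
\end{proof}

\subsection{Higher conormal modules}

Both cases of Theorem~\ref{thm:A} are contained in the following statement.

\begin{thm}\label{thm:sandwich}
Suppose $\pd_QR<\infty$. Let $n\geqslant1$ and let $J$ and $J'$ be ideals of $Q$ with
\[I^n\subset J\subset\overline{I^n}\qquad\text{and}\qquad
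IJ\subset J'\subset J\cap\overline{\m I^n}.\]
If $\pd_RJ/J'<\infty$, then $I$ is a complete intersection.
\end{thm}

\begin{proof}
The inclusions persist when the ideals are extended to $Q'$, so by
Remark~\ref{rke:extension} we may assume that $k$ is algebraically closed. Let
$U\subset I/\m I$ be the subspace of vectors that are nilpotent in the fiber ring
$\bigoplus_{i\geqslant0}I^i/\m I^i$.

We claim that every $f\in I$ whose class is not in $U$ is detected. Let
$\varphi:C^{\otimes n}\to J/J'$ be induced by multiplication. If
$\varphi(f\otimes\cdots\otimes f)\in\m(J/J')$, then $f^n\in\m J+J'\subset\overline{\m I^n}$.
An equation of integral dependence of degree $r$ gives $f^{nr}\in\m I^{nr}$, so the class of
$f$ lies in $U$. This proves the claim.

Lift a basis of a complement of $U$ to $h_1,\ldots,h_s\in I$. The fiber ring modulo the
classes of the $h_i$ is generated by nilpotent elements. Hence
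$I^r=(h_1,\ldots,h_s)I^{r-1}$ for $r\gg0$ by Nakayama's lemma. Thus $I$ and
$(h_1,\ldots,h_s)$ have the same radical, and $s\geqslant\grade I$. Now
Theorem~\ref{thm:criterion} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
If the immersion is regular, then $D$ is a projective bundle over $Y$. For the converse we
may assume that $V=\Spec(Q)$ and $Y=\Spec(R)$, so that
$D=\operatorname{Proj}\bigoplus_nI^n/I^{n+1}$. For $n\gg0$ we have
$H^0(D,\Or_D(n))=I^n/I^{n+1}$ and the higher cohomology of $\Or_D(n)$ vanishes. The
alternating \v{C}ech complex of a finite affine cover is then a bounded right resolution of
$I^n/I^{n+1}$ by $R$-modules of finite flat dimension. So $\pd_RI^n/I^{n+1}<\infty$, and we
apply Theorem~\ref{thm:A}.
\end{proof}

\begin{ex}
The hypothesis $\pd_QR<\infty$ is necessary, as the maximal ideal of a singular ring shows.
Also, $I^n/I^{n+1}$ cannot be replaced by its reflexive hull. Let $I$ define the cone over
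the complex twisted cubic at its vertex. On the punctured cone $C$ is the pullback of
$\Or_{\mathbb P^1}(-5)^{\oplus2}$, and the pullback of $\Or_{\mathbb P^1}(3)$ is trivial.
Therefore the reflexive hull of $I^3/I^4$ is free of rank four.
\end{ex}

\section{The canonical map and Euler characteristics}\label{sec:Euler}

In this section $K$ is a field of characteristic zero and
\[R=K[x_1,\ldots,x_{c+h}]_{\mathfrak n}/(f_1,\ldots,f_c)\]
is a reduced complete intersection of dimension $h\geqslant1$, where $\mathfrak n$ is a
maximal ideal. The cotangent complex of $R$ over $K$ is the complex $L:=[R^c\to R^{c+h}]$,
placed in degrees $1$ and $0$, whose differential has columns $df_1,\ldots,df_c$. Define a
chain map $\gamma:L^{\otimes h}\to R$ by setting, in degree zero,
\begin{equation}\label{eq:gamma}
\gamma(v_1\otimes\cdots\otimes v_h):=\det(v_1,\ldots,v_h,df_1,\ldots,df_c).
\end{equation}
The dualizing module $\omega_R$ is free of rank one. For a suitable choice of generator,
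$\gamma$ is the composite of $L^{\otimes h}\to\Omega^h_{R/K}$ with the canonical map
$\Omega^h_{R/K}\to\omega_R$ (see \cite[Proposition 1]{Pi} and \cite[Proposition 2.2]{BR}).

For a bounded complex $P$ with homology of finite length, set
$\chi(P):=\sum_i(-1)^i\operatorname{length}H_i(P)$. When $P$ is the Koszul complex of a
system of parameters, the next proposition follows from the theorem of Scheja and Storch
\cite{SS} that the Jacobian determinant of an Artinian complete intersection is nonzero in
characteristic zero.

\begin{prop}\label{prop:Euler}
Let $P$ be a perfect $R$-complex with homology of finite length. If the morphism
$1_P\otimes\gamma:P\otimes L^{\otimes h}\to P$ is zero in the derived category of $R$, then
$\chi(P)=0$.
\end{prop}

\begin{proof}
Write $R=\Or_{Y,y}$, where $Y$ is a reduced projective $K$-scheme of pure dimension $h$ and
$y$ is a closed point. We regard $P$ as a perfect complex on $Y$ supported at $y$. Let $L_Y$
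be the cotangent complex of $Y$ over $K$ and let $\at(P):P\to P\otimes L_Y[1]$ be the Atiyah
class \cite[IV.2.3]{Il}. Iterating it gives
\[\at(P)^h:P\longrightarrow P\otimes L_Y^{\otimes h}[h].\]
Denote by $\sigma\in H^h(Y,\Omega^h_{Y/K})$ the image of $\tr(\at(P)^h)$ under
$L_Y^{\otimes h}\to\Omega^h_{Y/K}$. Let $\lambda\in K$ be the image of $\sigma$ under
\[H^h(Y,\Omega^h_{Y/K})\longrightarrow H^h(Y,\omega_Y)\longrightarrow K,\]
where the first arrow is induced by the canonical map and the second is the trace of
duality theory. We compute $\lambda$ in two ways.

The morphism $P\otimes L_Y^{\otimes h}\to P\otimes\omega_Y$ has source and target supported
at $y$, so it is determined by its stalk there. This stalk is $1_P\otimes\gamma=0$. As the
trace is natural in the coefficients, $\sigma$ maps to zero in $H^h(Y,\omega_Y)$. Thus
$\lambda=0$.

Let $\pi:\widetilde Y\to Y$ be a resolution of singularities. The canonical map factors as
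$\Omega^h_{Y/K}\to\pi_*\omega_{\widetilde Y}\to\omega_Y$, and the second arrow is compatible
with the duality traces of $\widetilde Y$ and $Y$. Hence $\lambda$ is the duality trace of
$\pi^*\sigma$. Atiyah classes and their traces commute with pullback, and on a smooth
projective variety $\tr(\at^h)$ is $\pm h!$ times the class of $\ch_h$ in Hodge cohomology
(see \cite[Chapter V]{Il} and \cite{BF}). With the projection formula we obtain
\[\lambda=\pm h!\,\deg\big(\ch_h(\mathbf L\pi^*P)\cap[\widetilde Y]\big)
=\pm h!\,\deg\big(\ch_h(P)\cap[Y]\big).\]
The last degree is that of the Chern character localized at $y$. It can be computed on an
affine neighborhood $U$ of $y$ that is a complete intersection in an affine space. The
virtual tangent bundle of $U$ is trivial, so the Todd class of $U$ is $[U]$. The local
Riemann--Roch formula \cite[Example 18.3.12]{Fu} now gives
\[\deg\big(\ch_h(P)\cap[Y]\big)=[\kappa(y):K]\,\chi(P).\]
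Since $K$ has characteristic zero, $\lambda=0$ implies $\chi(P)=0$.
\end{proof}

We now have one tool for each half of condition (ii) in Theorem~\ref{thm:B}.
Corollary~\ref{cor:rank} will give the complete intersection property, and
Proposition~\ref{prop:Euler} will rule out singularities in small codimension.

\section{Differential forms of finite projective dimension}\label{sec:forms}

\subsection{The complete intersection property}

This step works over an arbitrary base.

\begin{prop}\label{prop:forms}
Let $\Lambda$ be a ring and let $Q$ be the localization of $\Lambda[x_1,\ldots,x_e]$ at a
prime ideal. Suppose $R=Q/I$ has finite flat dimension over $\Lambda$ and is smooth over
$\Lambda$, of relative dimension $d$, at some prime $\q$. If
$\pd_R\Omega^p_{R/\Lambda}<\infty$ for some $p$ with $1\leqslant p\leqslant d+1$, then $I$
is a complete intersection.
\end{prop}

\begin{proof}
The ring $R[x_1,\ldots,x_e]$ has finite flat dimension over $\Lambda[x_1,\ldots,x_e]$, and
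$R$ is its quotient by the regular sequence formed by the differences between the variables
and their images in $R$. So $\pd_QR<\infty$.

Set $F:=\Omega^1_{Q/\Lambda}\otimes_QR\cong R^e$. The kernel $B$ of
$\bigwedge^pF\to\Omega^p_{R/\Lambda}$ has finite projective dimension. It is generated by
the elements $df\wedge\beta$ with $f\in I$ and $\beta\in\bigwedge^{p-1}F$. Consider the
$R$-linear map
\[\varphi:C\longrightarrow N:=\Hom_R\big(\textstyle\bigwedge^{p-1}F,B\big),\qquad
\varphi(f)(\beta):=df\wedge\beta .\]
As $N$ is a finite direct sum of copies of $B$, we have $\pd_RN<\infty$. Let $s$ be the rank
of $\varphi\otimes_Rk$, and choose $h_1,\ldots,h_s\in I$ that map to a basis of its image.
By Nakayama's lemma the elements $dh_i\wedge\beta$ generate $B$. In other words,
\[\Omega^p_{R/\Lambda}=\textstyle\bigwedge^p\big(F/(dh_1,\ldots,dh_s)\big).\]
Let $s'\leqslant s$ be the dimension of the span of the $dh_i$ in $F\otimes_R\kappa(\q)$.
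Then $e-s'\geqslant d$, and comparing the fibers at $\q$ gives
$\binom{d}{p}=\binom{e-s'}{p}$. The function $m\mapsto\binom mp$ is strictly increasing for
$m\geqslant p-1$, so $s'=e-d$. By smoothness $I_\q$ is generated by a regular sequence of
length $e-d$. Hence $s\geqslant e-d\geqslant\grade I$, and Corollary~\ref{cor:rank} applies.
\end{proof}

\subsection{The codimension of the singular locus}

Let $A$ be a $\mathbb Q$-algebra, let $T:A^c\to A^e$ be a linear map with
$1\leqslant c\leqslant e$, and set $d:=e-c$. Denote by $\mathcal D_p(T)$ the complex
\[0\to\operatorname{Sym}^pA^c\to\operatorname{Sym}^{p-1}A^c\otimes A^e\to\cdots\to
A^c\otimes\textstyle\bigwedge^{p-1}A^e\to\bigwedge^pA^e\to0,\]
placed in degrees $p,\ldots,0$. Its formation commutes with base change, its zeroth homology
is $\bigwedge^p\operatorname{Coker}(T)$, and it is acyclic when $T$ is split injective. We
use two classical facts.

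\begin{enumerate}
\item (\cite[Section A2.6 and Theorem A2.10]{Ei95}) Let $T$ be the generic matrix over
$A=\mathbb Q[T_{ij}]$ and let $\af$ be the ideal of its $c\times c$ minors. For
$1\leqslant p\leqslant d+1$ there is a finitely generated $A/\af$-module $M$ with a finite
free resolution over $A$ whose part in degrees $\geqslant d+1-p$ is
$\mathcal D_p(T)[d+1-p]$. This resolution is the member $\mathcal C^{d-p}$ of the
Eagon--Northcott family of the transpose of $T$.
\item (\cite[Chapter IV, Appendix II]{Se} and \cite[Theorem 1]{Li}) Let $H_i$ be the Koszul
homology modules of a finitely generated module over a local ring with respect to a sequence
in the maximal ideal, and assume that they have finite length. If $j\geqslant1$ and
$H_i\neq0$ for some $i\geqslant j$, then
$\sum_{i\geqslant j}(-1)^{i-j}\operatorname{length}H_i>0$.
\end{enumerate}

\begin{prop}\label{prop:singular}
Suppose $\operatorname{char}(\Bbbk)=0$ and $X$ is a reduced local complete intersection of
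pure dimension $d$. Let $\xi$ be the generic point of an irreducible component of the
singular locus of $X$ and set $h:=\dim\Or_{X,\xi}$. If $h<p\leqslant d+1$, then
$\Omega^p_{X,\xi}$ has infinite projective dimension.
\end{prop}

\begin{proof}
Write $R:=\Or_{X,\xi}=Q/(f_1,\ldots,f_c)$, where $Q$ is a localization of
$\Bbbk[x_1,\ldots,x_e]$ and $e=d+c$. We have $c\geqslant1$, and $h\geqslant1$ because $X$ is
reduced. Let $\Phi:R^c\to R^e$ be the Jacobian matrix. Take $A$, $T$, $\af$ and $M$ as in
fact (1), and map $A$ to $R$ by $T\mapsto\Phi$. By the choice of $\xi$, the Jacobian ideal
$\af R$ is primary to the maximal ideal of $R$.

Let $\mathcal K$ be the Koszul complex of the entries of $T-\Phi$ on
$A\otimes_{\mathbb Q}R=R[T_{ij}]$. It is a differential graded (dg) algebra that resolves
$R$ and is flat over $A$. So the functor $-\otimes_A\mathcal K$, from $A$-complexes to
$R$-complexes, computes $-\otimes^{\mathbf L}_AR$. Set
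\[j:=d+2-p\geqslant1,\qquad \mathcal A:=(A/\af)\otimes_A\mathcal K,\qquad
P:=\tau_{\geqslant j}(M\otimes_A\mathcal K).\]
Here $\tau_{\geqslant j}$ denotes the subcomplex made of the cycles of degree $j$ and of all
the terms of higher degree. The homology of $M\otimes_A\mathcal K$ is finitely generated
over $R$ and is killed by $\af R$, so it has finite length. By fact (1) there is a
distinguished triangle
\begin{equation}\label{eq:triangle}
P[1-j]\longrightarrow\mathcal D_p(\Phi)\longrightarrow\Omega^p_{X,\xi}.
\end{equation}
Assume that $\pd_R\Omega^p_{X,\xi}<\infty$. Then $P$ is perfect by \eqref{eq:triangle}. We
will show that $\chi(P)$ is both nonzero and zero.

Since $\xi$ is singular, $\Phi\otimes\kappa(\xi)$ kills a nonzero vector $v$. Its power
$v^p$ is a nonzero cycle in the top degree of $\mathcal D_p(\Phi)\otimes\kappa(\xi)$. If
$\mathcal D_p(\Phi)$ were acyclic, we would have
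$\pd_R\Omega^p_{X,\xi}=p>h=\operatorname{depth}R$, contrary to the Auslander--Buchsbaum
formula. So $P$ has nonzero homology. Now $M\otimes_A\mathcal K$ is the Koszul complex of
$T-\Phi$ on the finitely generated $R[T_{ij}]$-module $M\otimes_{\mathbb Q}R$. Its homology
is unchanged by localizing at the maximal ideal generated by the entries of $T-\Phi$ and
the maximal ideal of $R$. Fact (2) gives
\begin{equation}\label{eq:nonzero}
\chi(P)\neq0 .
\end{equation}

The field $\kappa(\xi)$ has transcendence degree $d-h$ over $\Bbbk$. Renumber the variables
so that $x_{c+h+1},\ldots,x_e$ give a transcendence basis, and set
$K:=\Bbbk(x_{c+h+1},\ldots,x_e)$. Then $Q$ is the localization of $K[x_1,\ldots,x_{c+h}]$ at
a maximal ideal, and we are in the setting of Section~\ref{sec:Euler}. The differential of
$L$ consists of the first $c+h$ rows of $\Phi$. Let $L_A:=[A^c\to A^{c+h}]$ be given by the
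same rows of $T$. Formula \eqref{eq:gamma}, with the columns of this matrix in place of the
$df_i$, defines a chain map $\gamma_A:L_A^{\otimes h}\to A$ that specializes to $\gamma$. By
Laplace expansion its image lies in $\af$. Applying $-\otimes_A\mathcal K$, we find that the
composite
\begin{equation}\label{eq:composite}
L^{\otimes h}\xrightarrow{\ \gamma\ }R\xrightarrow{\ u\ }\mathcal A
\end{equation}
is zero in the derived category of $R$, where $u$ is the unit.

Because $\af M=0$, the complex $M\otimes_A\mathcal K$ is a dg $\mathcal A$-module. Because
$\mathcal A$ lives in nonnegative degrees, $P$ is a dg submodule. The terms of $\mathcal A$
are free over $R$, so $P\otimes_R\mathcal A$ computes the derived tensor product. The action
$P\otimes_R\mathcal A\to P$ is a retraction of $1_P\otimes u$. Tensoring
\eqref{eq:composite} with $P$ and composing with this retraction, we get
$1_P\otimes\gamma=0$. Proposition~\ref{prop:Euler} yields $\chi(P)=0$, which contradicts
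\eqref{eq:nonzero}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Set $R:=\Or_{X,x}$ and $d:=\dim_xX$.

Assume (ii). We may suppose that $R$ is singular. Let $\Phi$ be the Jacobian matrix of a
presentation of $R$ as a complete intersection. The complex $\mathcal D_p(\Phi)$ has length
$p$. A localization of $R$ of depth less than $p$ is regular, and there $\Phi$ is split
injective. By the acyclicity lemma of Peskine and Szpiro, $\mathcal D_p(\Phi)$ is a free
resolution of $\Omega^p_{X,x}$.

Assume (i). Let $\eta$ be the generic point of a component of dimension $d$ through $x$. We
claim that $X$ is smooth at $\eta$. Let $r\geqslant d$ be the minimal number of generators
of $\Omega^1_{X,\eta}$. If $r=d$, the claim is the Jacobian criterion. Otherwise
$r\geqslant p$. The module $\Omega^p_{X,\eta}$ is free, since it has finite projective
dimension over an Artinian ring, and it is minimally generated by $\binom rp$ elements. So
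every relation $w\in\Or_{X,\eta}^r$ among the generators of $\Omega^1_{X,\eta}$ satisfies
$w\wedge\bigwedge^{p-1}\Or_{X,\eta}^r=0$. As $p\leqslant r$, this forces $w=0$. Hence
$\Omega^1_{X,\eta}$ is free, which in characteristic zero implies smoothness. The claim is
proved.

By Proposition~\ref{prop:forms} with $\Lambda=\Bbbk$, the ring $R$ is a complete
intersection. In particular it has no embedded primes and all the components through $x$
have dimension $d$. The claim then shows that $R$ is reduced. After shrinking $X$ around $x$
we can apply Proposition~\ref{prop:singular}. Finite projective dimension localizes, so
every component of the singular locus through $x$ has codimension at least $p$. This is
$(R_{p-1})$.
\end{proof}

\subsection{A corollary and two examples}

In characteristic zero $\Omega^p_{R/\Bbbk}$ is a direct summand, as an $R$-module, of the
Hochschild homology $HH_p(R/\Bbbk)$ \cite[Section 1.3]{Lo}. The two modules coincide when
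$R$ is smooth, by the Hochschild--Kostant--Rosenberg theorem. Theorem~\ref{thm:B} therefore
gives the following.

\begin{cor}
Suppose $\operatorname{char}(\Bbbk)=0$. Set $R:=\Or_{X,x}$ and $d:=\dim_xX$. If
$HH_p(R/\Bbbk)$ has finite projective dimension for some $p$ with
$1\leqslant p\leqslant d+1$, then $R$ is a complete intersection satisfying $(R_{p-1})$. In
particular, $R$ is regular if and only if $\pd_RHH_{d+1}(R/\Bbbk)<\infty$.
\end{cor}

\begin{ex}
The range of $p$ in Theorem~\ref{thm:B} cannot be enlarged: every hypersurface of dimension
$d$, however singular, has $\Omega^{d+2}=0$.
\end{ex}

\begin{ex}\label{ex:char}
Let $\Bbbk$ have characteristic $q>0$ and let $R$ be the local ring of the surface $z^q=xy$
at the origin. Then $\Omega^3_{R/\Bbbk}\cong R/(x,y)$ has projective dimension two, although
$R$ is singular. So Theorem~\ref{thm:B} fails in positive characteristic. Observe that the
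length of this module is $q$, which vanishes in $\Bbbk$.
\end{ex}

\begin{thebibliography}{BGP}

\bibitem[Av]{Av} L.~L. Avramov, \emph{Modules of finite virtual projective dimension},
Invent. Math. \textbf{96} (1989), 71--101.

\bibitem[AB]{AB} L.~L. Avramov and R.-O. Buchweitz, \emph{Support varieties and cohomology
over complete intersections}, Invent. Math. \textbf{142} (2000), 285--318.

\bibitem[AH]{AH} L.~L. Avramov and J. Herzog, \emph{Jacobian criteria for complete
intersections. The graded case}, Invent. Math. \textbf{117} (1994), 75--88.

\bibitem[BR]{BR} A. Bengu\c{s}-Lasnier and A. Rangachev, \emph{The complete intersection
discrepancy of a curve I: Numerical invariants}, with an appendix by M. Chardin, arXiv
preprint, 2025.

\bibitem[Br]{Br} B. Briggs, \emph{Vasconcelos' conjecture on the conormal module}, Invent.
Math. \textbf{227} (2022), 415--428.

\bibitem[BGP]{BGP} B. Briggs, E. Grifo and J. Pollitz, \emph{Bounds on cohomological support
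varieties}, Trans. Amer. Math. Soc. Ser. B \textbf{11} (2024), 703--726.

\bibitem[BI]{BI} B. Briggs and S.~B. Iyengar, \emph{Rigidity properties of the cotangent
complex}, J. Amer. Math. Soc. \textbf{36} (2023), 291--310.

\bibitem[BF]{BF} R.-O. Buchweitz and H. Flenner, \emph{A semiregularity map for modules and
applications to deformations}, Compositio Math. \textbf{137} (2003), 135--210.

\bibitem[CN]{CN} R.~C. Cowsik and M.~V. Nori, \emph{On the fibres of blowing up}, J. Indian
Math. Soc. \textbf{40} (1976), 217--222.

\bibitem[Ei80]{Ei80} D. Eisenbud, \emph{Homological algebra on a complete intersection, with
an application to group representations}, Trans. Amer. Math. Soc. \textbf{260} (1980),
35--64.

\bibitem[Ei95]{Ei95} D. Eisenbud, \emph{Commutative algebra with a view toward algebraic
geometry}, Graduate Texts in Math. 150, Springer, 1995.

\bibitem[Fe]{Fe} D. Ferrand, \emph{Suite r\'eguli\`ere et intersection compl\`ete}, C. R.
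Acad. Sci. Paris S\'er. A-B \textbf{264} (1967), A427--A428.

\bibitem[Fu]{Fu} W. Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem[EGA]{EGA} A. Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique III,
premi\`ere partie}, Publ. Math. IH\'ES \textbf{11} (1961).

\bibitem[HM]{HM} T.~H. H\`a and N.~C. Minh, \emph{Cohen--Macaulay higher conormal and
K\"ahler differential modules of squarefree monomial ideals}, arXiv:2609.18071.

\bibitem[HBI]{HBI} J. Herzog, \emph{Homological properties of the module of differentials},
with an appendix by B. Briggs and S.~B. Iyengar, arXiv:2502.14159.

\bibitem[Ho]{Ho} M.~J. Hopkins, \emph{Global methods in homotopy theory}, in: Homotopy theory
(Durham, 1985), London Math. Soc. Lecture Note Ser. 117, 1987, 73--96.

\bibitem[Il]{Il} L. Illusie, \emph{Complexe cotangent et d\'eformations I}, Lecture Notes in
Math. 239, Springer, 1971.

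\bibitem[Ka]{Ka} I. Kaplansky, \emph{Commutative rings}, revised edition, University of
Chicago Press, 1974.

\bibitem[Le]{Le} K. Lebelt, \emph{Freie Aufl\"osungen \"au{\ss}erer Potenzen}, Manuscripta
Math. \textbf{21} (1977), 341--355.

\bibitem[Li]{Li} S. Lichtenbaum, \emph{On the vanishing of Tor in regular local rings},
Illinois J. Math. \textbf{10} (1966), 220--226.

\bibitem[Lo]{Lo} J.-L. Loday, \emph{Cyclic homology}, second edition, Springer, 1998.

\bibitem[Ne]{Ne} A. Neeman, \emph{The chromatic tower for $D(R)$}, Topology \textbf{31}
(1992), 519--532.

\bibitem[Pi]{Pi} R. Piene, \emph{Ideals associated to a desingularization}, in: Algebraic
geometry (Copenhagen, 1978), Lecture Notes in Math. 732, Springer, 1979, 503--517.

\bibitem[SS]{SS} G. Scheja and U. Storch, \emph{\"Uber Spurfunktionen bei vollst\"andigen
Durchschnitten}, J. Reine Angew. Math. \textbf{278/279} (1975), 174--190.

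\bibitem[Se]{Se} J.-P. Serre, \emph{Local algebra}, Springer, 2000.

\bibitem[Th]{Th} R.~W. Thomason, \emph{The classification of triangulated subcategories},
Compositio Math. \textbf{105} (1997), 1--27.

\bibitem[V67]{V67} W.~V. Vasconcelos, \emph{Ideals generated by $R$-sequences}, J. Algebra
\textbf{6} (1967), 309--316.

\bibitem[V78]{V78} W.~V. Vasconcelos, \emph{On the homology of $I/I^2$}, Comm. Algebra
\textbf{6} (1978), 1801--1809.

\end{thebibliography}

\end{document}
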